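\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}\ }
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\im}{\operatorname{Im}}

\title{Exact Yang--Lee edge exponents\\ for long-range Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Yang--Lee edge of ferromagnetic Ising models on $\Z^d$ with couplings of order $|x|^{-d-\alpha}$, at any temperature above the critical one. For $d/3<\alpha<1$ we prove that the fraction of Lee--Yang zeros within distance $\delta$ of the edge is of order $\delta^{1+\sigma}$, with the nonclassical exponent $\sigma=(d-\alpha)/(d+\alpha)$. We also find the exponents of the two-point function and of the correlation length. For $\alpha<d/3$ we obtain $\sigma=1/2$. In particular, we determine $\sigma$ for Dyson's chain in the whole range $0<\alpha\le1$ in which it has a phase transition. We use no small parameter and no hierarchical approximation. The main tool is a renormalization group for complex weights, in which each scale is integrated by stationary phase and the remainder is controlled by the width of an analyticity domain.
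\end{abstract}

\section{Introduction}

A long-standing conjecture in statistical mechanics is that a ferromagnet above its critical temperature has a universal critical point at an imaginary value of the magnetic field. Consider the Ising partition function in the field $i\theta$,
\begin{equation}\label{eq:Z0}
Z(\theta)=\sum_{s\in\{\pm1\}^\Lambda}\exp\Big(\sum_{\{x,y\}}J(x-y)s_xs_y+i\theta\sum_xs_x\Big),\qquad J\ge0 .
\end{equation}
By the Lee--Yang theorem \cite{LY}, all its zeros are real. In infinite volume they are distributed according to a measure $\mu$, which at high temperature leaves a gap $(-\theta_c,\theta_c)$. The conjecture, due to Kortman and Griffiths \cite{KG} and to Fisher \cite{Fi}, is that
\begin{equation}\label{eq:conj}
\mu([\theta_c,\theta_c+\delta])\approx\delta^{1+\sigma}\qquad\text{as }\delta\to0^+,
\end{equation}
with an exponent $\sigma$ that depends neither on the temperature nor on the microscopic details.

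The physics of this singularity is well developed. Fisher identified it with the critical point of the $i\varphi^3$ theory and predicted $\sigma=1/2$ for $d>6$, and Cardy \cite{Ca} derived $\sigma=-1/6$ for $d=2$ from conformal invariance. For couplings $J(x)\approx|x|^{-d-\alpha}$, the scaling relation $\sigma=(d-2+\eta)/(d+2-\eta)$ and the long-range value $\eta=2-\alpha$ of \cite{FMN} lead to the prediction
\begin{equation}\label{eq:sigma}
\sigma=\min\Big\{\frac12,\ \frac{d-\alpha}{d+\alpha}\Big\},
\end{equation}
as long as $\alpha$ is below a crossover to short-range behavior. See \cite{GU,Ja,LCFD} for numerical and field-theoretic studies.

Much less has been proved. The exponent can be computed for the Curie--Weiss model ($\sigma=1/2$) and for the nearest-neighbor chain ($\sigma=-1/2$). The zeros are understood on the diamond hierarchical lattice \cite{BLR}, and on $\Z^d$ at very low temperature \cite{BBCKK}, where there is no edge. Camia, Jiang and Newman \cite{CJN} proved that the first zero is monotone in the couplings. Jiang and Newman \cite{JN} deduced, for finite-range models, that it converges to the nearest singularity of the free energy; see also \cite{BCS} for the size of the gap in the plane. These results locate the edge but do not give its exponent. The recent work \cite{Wa} derives consequences of the power law for the density. We have not found in the literature a proof of (\ref{eq:sigma}) for any power-law interaction on $\Z^d$.

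A renormalization group (RG) approach to this problem meets three obstacles:
\begin{itemize}
\item[(i)] the weights in (\ref{eq:Z0}) are complex, and the Gaussian integration that adds one scale of the interaction does not have a positive covariance;
\item[(ii)] for $d<3\alpha$ the critical point is not Gaussian, and there is no small parameter;
\item[(iii)] on $\Z^d$ the flow does not close on functions of a single variable.
\end{itemize}
Our starting point is the way in which Antinucci, Fresta and Porta \cite{AFP} dealt with an obstacle of type (i), in a hierarchical supersymmetric model for disordered semimetals. They replace each oscillatory Gaussian integral by its stationary phase expansion. They bound the remainder by Cauchy estimates, in a domain of complex fields that is wide compared with the fluctuations. In the spirit of \cite{GK}, this domain grows at each step, so that the procedure can be iterated. We use this scheme, without supersymmetry. In our setting the analyticity domain is the zero-free region, and its width is the quantity that we want to compute.

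For $d>3\alpha$ the scheme applies directly. For $d<3\alpha$ we use it to reach a contradiction. If the domain were too wide on one scale, stationary phase would be accurate there, and the domain would be wider still on the next scale. After finitely many steps it would exceed the period of $Z$. This gives the sharp upper bound in (\ref{eq:conj}). The matching lower bound, and the solution of (iii), come from correlation inequalities in an imaginary field.

The closest precedent for the geometric part of the argument is Hutchcroft's work on long-range percolation \cite{Hu1,Hu2}. We borrow from it the flow in a cutoff on the interaction, the bootstrap for $d>3\alpha$, and the principle that the failure of the mean-field flow for $d<3\alpha$ forces hyperscaling. The probabilistic tools used there are not available for complex weights.

The plan is the following. Section \ref{sec:model} defines the model and states the main result, Theorem \ref{thm:main}. Section \ref{sec:RG} develops the RG analysis, and Section \ref{sec:proof} deduces the theorem from it. Appendix \ref{app:lem} contains the proofs of the technical lemmas, and Appendix \ref{app:lim} treats the infinite-volume limit.

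\section{The model}\label{sec:model}

\subsection{The Ising model in an imaginary field}
Let $J:\Z^d\to[0,\infty)$ be even, with $J(0)=0$ and $\|J\|:=\sum_xJ(x)<\infty$. The inverse temperature is absorbed in $J$, and $|x|$ denotes the sup norm. We shall refer to three conditions:
\begin{itemize}
\item[$(L_\alpha)$] $J(x)\ge c|x|^{-d-\alpha}$ for all $x\ne0$;
\item[$(U_\alpha)$] $J(x)\le C|x|^{-d-\alpha}$ for all $x\ne0$;
\item[$(H)$] $\sum_x\langle s_0s_x\rangle<\infty$, in the free infinite-volume state at zero field.
\end{itemize}
By \cite{ABF}, condition $(H)$ holds exactly when the temperature is above the critical one.

Let $L\ge3$ be odd. Let $\Lambda$ be the torus $\Z^d/L\Z^d$, whose points we represent in the cube $|x|<L/2$, and define $Z$ by (\ref{eq:Z0}). With $\langle\cdot\rangle$ the corresponding complex average, we set
\[
M_L(\theta):=-i\langle s_0\rangle,\qquad G_L(x;\theta):=\langle s_0s_x\rangle-\langle s_0\rangle\langle s_x\rangle,\qquad \chi_L:=M_L'=\sum_xG_L(x;\cdot).
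\]
These functions are real for real $\theta$.

\subsection{The Lee--Yang measure}
The function $Z$ is even and has $|\Lambda|$ zeros in $\mathbb R/\pi\Z$. Let $\mu_L$ be their empirical measure, and let $\theta_L\in(0,\pi/2]$ be the first positive zero. Then
\begin{equation}\label{eq:stielt}
M_L(\theta)=\int\cot(\phi-\theta)\,\mu_L(d\phi),\qquad \chi_L(\theta)=\int\frac{\mu_L(d\phi)}{\sin^2(\phi-\theta)} .
\end{equation}
The existence of the pressure in a real field and Vitali's theorem imply, as usual, that $\mu_L$ converges weakly to a measure $\mu$. We define $M$ and $\chi$ by (\ref{eq:stielt}) with $\mu$ in place of $\mu_L$. The \emph{Yang--Lee edge} $\theta_c$ is the smallest nonnegative point of the support of $\mu$.

\begin{proposition}\label{prp:lim}
Assume $(H)$. Then $\sup_L\chi_L(0)<\infty$ and $\theta_L\to\theta_c>0$. Moreover $M_L\to M$ and $\chi_L\to\chi$, locally uniformly in $|\theta|<\theta_c$. Along a subsequence, every $G_L(x;\cdot)$ converges in the same sense.
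\end{proposition}
\begin{proof} See Appendix \ref{app:lim}. \end{proof}

Let $G(x;\theta)$ be any such limit. It is nonnegative and nondecreasing on $[0,\theta_c)$ by Lemma \ref{lem:pos} below, and we define $G(x;\theta_c)$ as its limit at $\theta_c$. The correlation length $\xi(\theta)$ is the least integer $r\ge1$ with $\sum_{|x|\le r}G(x;\theta)\ge\chi(\theta)/2$.

\begin{remark}
The constants $c,C>0$ may change from line to line. They may depend on $d$, $\alpha$ and $J$, but never on the volume, the field or the scale. We write $f\asymp g$ for $cg\le f\le Cg$.
\end{remark}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\alpha>0$. Assume $(L_\alpha)$, $(U_\alpha)$ and $(H)$, and define $\sigma$ by (\ref{eq:sigma}). The following statements hold for small $\delta>0$.
\begin{itemize}
\item[(i)] Let $d/3<\alpha<1$, so that $\sigma=(d-\alpha)/(d+\alpha)$. Then
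\begin{equation}\label{eq:main}
\mu([\theta_c,\theta_c+\delta])\asymp\delta^{1+\sigma},\qquad \chi(\theta_c-\delta)\asymp\delta^{\sigma-1}.
\end{equation}
Furthermore, for $r\ge1$,
\begin{equation}\label{eq:main2}
\sum_{|x|\le r}G(x;\theta_c)\asymp r^\alpha,\qquad \xi(\theta_c-\delta)\asymp\delta^{-\frac2{d+\alpha}} .
\end{equation}
\item[(ii)] If $\alpha<d/3$, then (\ref{eq:main}) holds with $\sigma=1/2$.
\item[(iii)] If $\alpha=d/3$ or $\alpha=1$, then (\ref{eq:main}) holds up to factors $\delta^{o(1)}$.
\item[(iv)] The two upper bounds in (\ref{eq:main}) hold for every $\alpha\ne d/3$.
\item[(v)] If $\alpha<d$, then $\mu$ has a bounded density.
\end{itemize}
Condition $(U_\alpha)$ is not needed in (ii), (iv) and (v), and $(H)$ is not needed in (v).
\end{theorem}

\begin{remark}
The theorem proves the prediction (\ref{eq:sigma}) for all $\alpha\le\max\{1,d/3\}$. For $d=1$, this is the whole range in which the chain has a phase transition \cite{Dy,FS}. In the customary notation, (\ref{eq:main2}) says that $\eta=2-\alpha$ and $\nu=2/(d+\alpha)$. Thus the hyperscaling relation $d\nu=1+\sigma$ holds.
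\end{remark}

\step{Relation with faster decaying interactions.}
For $\alpha>\max\{1,d/3\}$ we obtain only the upper bounds, and we do not determine $\sigma$. What is missing is the estimate $\xi\le C\chi^{1/\alpha}$, which we prove only for $\alpha<1$. The upper bound still has content. For the chain with $\alpha<3$ it gives $\mu([\theta_c,\theta_c+\delta])=o(\delta^{1/2})$. An arbitrarily weak tail therefore changes the nearest-neighbor exponent even when $2<\alpha<3$, in agreement with Janssen's prediction \cite{Ja}. We also do not determine the logarithmic corrections in (iii). Finally, (\ref{eq:main}) concerns the integral of the density, and not its pointwise values.

\section{Renormalization group analysis: the effective potential flow}\label{sec:RG}

In this section and in Appendix \ref{app:lem} the volume is finite, and we drop the index $L$. We write $\bar\theta$ for the first positive zero. We also set
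\[
D:=d/\alpha .
\]
The outcome of the analysis is Theorem \ref{thm:flow}.

\subsection{The effective potential}
Let $V$ be a finite set with couplings $J_{xy}\ge0$ and fields $\theta_x$. Define $Z_V$ as in (\ref{eq:Z0}), with $\theta\sum s_x$ replaced by $\sum\theta_xs_x$. The \emph{effective potential} is $W:=-\log Z_V$. Subscripts denote derivatives in the fields. Thus $W_x=-i\langle s_x\rangle$, the function $W_{xy}$ is the truncated two-point function, and
\begin{equation}\label{eq:dJ}
W_{xx}=1+W_x^2,\qquad \frac{\partial W}{\partial J_{xy}}=W_xW_y-W_{xy}.
\end{equation}
On the torus, in a uniform field, $W_x=M$ and $W_{xy}=G(x-y)$.

We use the following result of Shlosman \cite{Sh} and of Camia, Jiang and Newman \cite[Theorem 1]{CJN}. If $u_{2k}$ is the joint cumulant at zero field of $2k$ spins, not necessarily distinct, then $(-1)^{k-1}u_{2k}$ is nonnegative and nondecreasing in each coupling.

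\begin{lemma}[Positivity]\label{lem:pos}
The first zero $\bar\theta$ is nonincreasing in each coupling. In a uniform field $|\theta|<\bar\theta$, every derivative $W_{x_1\dots x_n}$, $n\ge1$, is a convergent power series in $\theta$. Its coefficients are nonnegative and nondecreasing in each coupling.
\end{lemma}
\begin{proof}
The derivatives of $W$ at zero field vanish at odd orders, and equal $(-1)^{k-1}u_{2k}$ at order $2k$. In a uniform field the Taylor series has radius $\bar\theta$, by the Lee--Yang theorem. Having nonnegative coefficients, the multivariate series then converges for $\max_x|\theta_x|<\bar\theta$. So does the series for any smaller couplings.
\end{proof}

Comparison with $J=0$ gives $M\ge\tan\theta$, $\chi\ge1$ and $\chi'\ge2\theta$ on $[0,\bar\theta)$. The next two lemmas hold on the torus for every even interaction $J\ge0$.

\begin{lemma}[Cauchy estimates]\label{lem:cau}
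The function $\log\chi$ is convex on $[0,\bar\theta)$. Let $0<\theta<\bar\theta$ and $\ell:=\min\{\theta,\bar\theta-\theta\}$. Then, with a universal constant $C$,
\[
\chi'\le C\chi/\ell,\qquad \chi''\le C\chi'/\ell,\qquad \chi'''\le C\chi'/\ell^2 .
\]
\end{lemma}

\begin{lemma}[Correlation inequalities]\label{lem:corr}
Let $0\le\theta<\bar\theta$. Then:
\begin{itemize}
\item[(a)] $W_{xyz}\le2\sqrt{W_{xy}W_{yz}W_{zx}}$ for all $x,y,z$;
\item[(b)] $\chi'\le(1+2\|J\|)\chi^3$;
\item[(c)] $\sum_xG(x)\min\{1,|x|/r\}\le2\chi^2\sum_xJ(x)\min\{1,|x|/r\}$ for all $r>0$.
\end{itemize}
\end{lemma}
\begin{proof} Both lemmas are proved in Appendix \ref{app:lem}. \end{proof}

Since $\chi$ diverges at $\bar\theta$, integrating (b) gives
\begin{equation}\label{eq:room}
\bar\theta-\theta\ge\frac{\chi(\theta)^{-2}}{2(1+2\|J\|)} .
\end{equation}

We shall prove the following theorem.

\begin{theorem}[Effective potential flow]\label{thm:flow}
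Assume $(L_\alpha)$, and in (i) and (ii) also $(H)$. There is $a_*>0$ such that, for all large $L$:
\begin{itemize}
\item[(i)] If $D<3$ and $L^{-\alpha}\le a\le a_*$, the set of $\theta\in[0,\bar\theta)$ with $a\le1/\chi(\theta)\le2a$ has length at most $Ca^{(D+1)/2}$.
\item[(ii)] If $D>3$, $\theta_c/2\le\theta<\bar\theta$ and $L^{-\alpha}\le1/\chi(\theta)\le a_*$, then $\chi'(\theta)\ge c\chi(\theta)^3$.
\item[(iii)] If $D>1$ and $\im\zeta\ge L^{-d}$, then $\im M(\zeta)\le C$.
\end{itemize}
\end{theorem}

\subsection{Setting up the flow}
We remove the weakest bonds first. For $0\le\lambda<\max_\Lambda J$, let
\[
J_\tau:=(J-\lambda)_+,\qquad \tau:=\sum_{x\in\Lambda}\min\{J(x),\lambda\}.
\]
The removed strength $\tau$ is continuous and strictly increasing in $\lambda$. We use it as the scale parameter, and $\tau=0$ is the original model. Its range contains $[0,J_*)$, where $J_*>0$ is the value of $J$ at a fixed unit vector. Except at finitely many values of $\tau$,
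\[
\partial_\tau J_\tau=-K,\qquad K:=N^{-1}\mathbf 1_S,\qquad S:=\{x\in\Lambda:J(x)>\lambda\},\qquad N:=|S| .
\]
We claim that $(L_\alpha)$ implies
\begin{equation}\label{eq:N}
N^{-1}\le C(\tau^D+L^{-d}).
\end{equation}
This is clear if $S=\Lambda\setminus\{0\}$. Otherwise there is $x\notin S$ with $0<|x|\le CN^{1/d}$. Then $\lambda\ge J(x)\ge cN^{-1-1/D}$, and so $\tau\ge N\lambda\ge cN^{-1/D}$.

Adding $tK$ to the interaction acts on the partition function as the operator $\exp(-\frac t2\sum_{x,y}K(x-y)\partial_x\partial_y)$. This is the Gaussian integration mentioned in the introduction. Its infinitesimal form follows from (\ref{eq:dJ}): in a uniform field,
\begin{equation}\label{eq:flow}
\partial_\tau\frac{W}{|\Lambda|}=-\frac12M^2+\frac12\E,\qquad \E(\theta):=\sum_xK(x)G(x;\theta).
\end{equation}
Here all quantities refer to $J_\tau$. The first term is the stationary phase contribution, and $\E$ is the exact remainder.

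The flow is simplest at fixed magnetization. For each $\tau$, the function $M_\tau$ is a convex increasing bijection from $[0,\bar\theta_\tau)$ to $[0,\infty)$. Let $\vartheta_\tau(m)$ be its inverse. It is concave, increasing and smaller than $\pi/2$. We set
\[
u:=\partial_m\vartheta=1/\chi,\qquad g:=-\partial_mu=\chi'/\chi^3 ,
\]
where primes always denote derivatives in $\theta$, so that $\partial_m=u\,\partial_\theta$. By the implicit function theorem, these functions are continuous and piecewise smooth in $\tau$. Eq.~(\ref{eq:flow}) gives $\partial_\tau M=-M\chi+\E'/2$, and hence
\begin{equation}\label{eq:flowm}
\partial_\tau\vartheta=m-\tfrac12\partial_m\E,\qquad \partial_\tau u=1-\tfrac12\partial_m^2\E,\qquad \partial_\tau g=\tfrac12\partial_m^3\E .
\end{equation}

\begin{lemma}[Bounds for the remainder]\label{lem:rem}
Let $K$ be the uniform probability on any set of $N$ points of $\Lambda$, and let $0\le\theta<\bar\theta$. Then
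\begin{equation}\label{eq:rem}
0\le\partial_\theta^k\E\le N^{-1}\partial_\theta^k\chi\quad(k\ge0),\qquad 0\le\tfrac12\partial_m\E\le\sqrt\E .
\end{equation}
Consequently, both $\sqrt\E$ and $m-\sqrt\E$ are nondecreasing in $m$.
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{lem:pos}. For the second, Lemma \ref{lem:corr}(a) and two uses of the Cauchy--Schwarz inequality give
\[
0\le\E'=\sum_{x,z}K(x)W_{0xz}\le2\sum_xK(x)\sqrt{G(x)}\sum_z\sqrt{G(z)G(x-z)}\le2\chi\sqrt\E .
\]
Dividing by $2\chi$ proves (\ref{eq:rem}). It follows that $0\le\partial_m\sqrt{\E+\varepsilon}\le1$ for every $\varepsilon>0$, which gives the last statement.
\end{proof}

\subsection{The nonclassical regime}
Let $D<3$. We measure the analyticity domain through the following notion.

\begin{definition}
A triple $(\tau,a,\Delta)$ is a \emph{plateau} if $\tau\le2a$ and there is a closed interval of length $\Delta$ in $[0,\infty)$ on which $a\le u_\tau(m)\le2a$.
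\end{definition}

A plateau corresponds to a zero-free interval of fields of length about $a\Delta$. On the scale $\tau\approx a$, the fluctuations of the field have size $\sqrt{a/N}\approx a^{(D+1)/2}$. So the relevant ratio is $\Delta/a^{(D-1)/2}$. The next proposition shows that this ratio cannot decrease once it is large.

Fix $B\ge9$ such that $B^{(3-D)/2}\ge72$. By Proposition \ref{prp:lim} we can then fix $a_*>0$ such that
\begin{equation}\label{eq:astar}
2Ba_*<J_*,\qquad 2Ba_*\sup_L\chi_L(0)<1 .
\end{equation}

\begin{proposition}[General integration step]\label{prp:step}
There is a constant $\kappa$ with the following property. Suppose that $(\tau,a,\Delta)$ is a plateau, with $L^{-\alpha}\le a\le a_*$ and $\Delta\ge\kappa a^{(D-1)/2}$. Then $(\tau+Ba,\,Ba,\,B\Delta/72)$ is a plateau.
\end{proposition}
\begin{proof}
Let $[p,p+\Delta]$ be the given interval. Put $n:=p+\Delta/2$, $\bar n:=p+\Delta$ and $t:=Ba$. We follow the flow for $\tau'\in[\tau,\tau+t]$. Since $\tau+t\le2t$, Eq.~(\ref{eq:N}) gives $N^{-1}\le Ca^D$ in this range.

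\step{Persistence of the domain.}
As long as $u_{\tau'}(n)\ge a/2$, Lemma \ref{lem:rem} gives $\E_{\tau'}(n)\le Ca^{D-1}$. For $\kappa$ large enough this implies
\begin{equation}\label{eq:small}
\sqrt{\E_{\tau'}(n)}\le\frac{\Delta}{8B}.
\end{equation}
At $\bar n$ we have no bound on $\E$. However, (\ref{eq:flowm}) and Lemma \ref{lem:rem} show that
\[
\partial_{\tau'}\vartheta(\bar n)\ge\bar n-\sqrt{\E(\bar n)}\ge n-\sqrt{\E(n)},\qquad \partial_{\tau'}\vartheta(n)\le n .
\]
Initially $\vartheta_\tau(\bar n)-\vartheta_\tau(n)\ge a\Delta/2$. Therefore, as long as $u_{\tau'}(n)\ge a/2$,
\[
\vartheta_{\tau'}(\bar n)-\vartheta_{\tau'}(n)\ge\frac{a\Delta}2-\frac{t\Delta}{8B}=\frac{3a\Delta}8 .
\]
By concavity this gives $u_{\tau'}(n)\ge3a/4$, which improves the assumption. By continuity, (\ref{eq:small}) holds on all of $[\tau,\tau+t]$.

\step{Stationary phase.}
For $m\le n$ we have $\E(m)\le\E(n)$. Integrating (\ref{eq:flowm}) and using (\ref{eq:rem}) and (\ref{eq:small}), we get
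\[
\vartheta_{\tau+t}(m)=\vartheta_\tau(m)+tm-R(m),\qquad 0\le R(m)\le a\Delta/8 .
\]
Divide $[p,n]$ into three equal parts, at $q_1:=p+\Delta/6$ and $q_2:=p+\Delta/3$. On each part, the mean slope of $\vartheta_{\tau+t}$ lies between $t+a-3a/4$ and $t+2a+3a/4$. Concavity, applied to the first and to the third part, yields
\begin{equation}\label{eq:flat}
t\le u_{\tau+t}(q_2)\le u_{\tau+t}(q_1)\le t+3a .
\end{equation}

\step{Growth of the domain.}
Let $Y(m):=1/u_{\tau+t}(m)$. Since $\partial_mY=\chi'/\chi$, Lemma \ref{lem:cau} shows that $Y$ is increasing and convex. By (\ref{eq:flat}) and $B\ge9$,
\[
Y(q_2)\le\frac1t,\qquad Y(q_1)\ge\frac3{4t},\qquad Y(q_2)-Y(q_1)\le\frac{3a}{t^2}.
\]
Hence $\partial_mY\le18a/(t^2\Delta)$ on $[0,q_1]$. For every $m\ge0$ in the interval $I:=[q_1-B\Delta/72,\,q_1]$ we obtain
\[
\frac1t\ge Y(m)\ge\frac3{4t}-\frac{18aB}{72t^2}=\frac1{2t}.
\]
On the other hand $Y(0)\le\chi_L(0)<1/(2t)$, by Lemma \ref{lem:pos} and (\ref{eq:astar}). So $0\notin I$, and $I$ is contained in $[0,\infty)$. We have shown that $t\le u_{\tau+t}\le2t$ on $I$, as required.
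\end{proof}

\step{Proof of Theorem \ref{thm:flow}(i).}
The set in the statement is an interval, which we may assume to be nonempty. Its image under $M$ defines a plateau $(0,a,\Delta)$. Let $Q:=\Delta/a^{(D-1)/2}$, and suppose that $Q\ge\kappa$. By the choice of $B$ we have $B/72\ge B^{(D-1)/2}$, so Proposition \ref{prp:step} does not decrease this ratio. We may thus iterate it until we reach a plateau $(\tau',a',\Delta')$ with $a'>a_*$. Across that plateau $\vartheta_{\tau'}$ increases by at least $a'\Delta'$, so that $a'\Delta'\le\pi/2$. Hence
\[
Q\le\Delta'(a')^{-(D-1)/2}\le\tfrac\pi2\,a_*^{-(D+1)/2}.
\]
In either case $Q\le C$. The interval of fields has length at most $2a\Delta\le Ca^{(D+1)/2}$. \qed

\subsection{The mean-field regime}
We now prove Theorem \ref{thm:flow}(ii). Let $D>3$ and let $\theta$ be as in the statement. We follow the flow at the fixed value $m=M(\theta)$, for $0\le\tau\le a_*$, where $a_*<J_*$ will be chosen small.

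By Lemma \ref{lem:pos}, $\vartheta_\tau(m)\ge\theta\ge\theta_c/2$. Together with (\ref{eq:room}) and $u\le1$, this shows that the radius $\ell$ in Lemma \ref{lem:cau} satisfies $\ell\ge cu^2$ along the flow. That lemma and (\ref{eq:rem}) give
\[
|u'|\le Cu/\ell,\qquad |u''|\le Cu/\ell^2,\qquad 0\le\partial_\theta^k\E\le C\chi'\ell^{1-k}/N\quad(k=1,2,3).
\]
We insert these bounds in
\[
\partial_m^2\E=u^2\E''+uu'\E',\qquad \partial_m^3\E=u^3\E'''+3u^2u'\E''+\big(u^2u''+u(u')^2\big)\E' .
\]
Using $\chi'\le C/(u\ell)$ in the first formula and $u^3\chi'=g$ in the second, we find
\begin{equation}\label{eq:mf}
|\partial_m^2\E|\le\frac{Cu}{N\ell^2}\le\frac{C}{Nu^3},\qquad |\partial_m^3\E|\le\frac{Cg}{N\ell^2}\le\frac{Cg}{Nu^4}.
\end{equation}
Since $L^{-\alpha}\le u_0$, Eq.~(\ref{eq:N}) gives $N^{-1}\le C(u_0+\tau)^D$. As long as $u_\tau\ge(u_0+\tau)/2$, we therefore have $|\partial_m^2\E|\le C(u_0+\tau)^{D-3}\le1$, provided $a_*$ is small. Then $\partial_\tau u\ge1/2$ by (\ref{eq:flowm}). By continuity, $u_\tau\ge u_0+\tau/2$ on all of $[0,a_*]$.

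The last equation in (\ref{eq:flowm}) and the second bound in (\ref{eq:mf}) now give
\[
\Big|\log\frac{g_{a_*}}{g_0}\Big|\le C\int_0^{a_*}(u_0+\tau)^{D-4}\,d\tau\le C .
\]
On the last scale $\chi'\ge2\vartheta_{a_*}(m)\ge\theta_c$ and $u\ge a_*/2$. Thus $g_{a_*}\ge c$, and so $g_0\ge c$. \qed

\subsection{The flow at complex fields}
Finally we prove Theorem \ref{thm:flow}(iii), using characteristics as in random matrix theory \cite{SW}. In its multivariate form, the Lee--Yang theorem states that the polynomial $e^{i\sum\theta_x}Z$ in the variables $e^{2i\theta_x}$ has no zeros in the open unit polydisc. Suppose that all fields have positive imaginary part. Writing $Z=A_+e^{i\theta_0}+A_-e^{-i\theta_0}$, we get $|A_+|\le|A_-|$ and $A_-\neq0$. Therefore $W_0=i(1-\omega)/(1+\omega)$ with $|\omega|<1$, and $\im W_0>0$.

Let $\zeta$ be a uniform field with $\im\zeta>0$, and add $\omega$ to the fields in $S$. Then $W_0$ becomes a holomorphic function of $\omega$, with positive imaginary part for $\im\omega>-\im\zeta$. Its derivative at $0$ is $N\E(\zeta)$. The Schwarz--Pick lemma, followed by the inequalities of Harnack and Cauchy, gives
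\[
|\E(\zeta)|\le\frac{\im M(\zeta)}{N\im\zeta},\qquad |\E'(\zeta)|\le\frac{C\im M(\zeta)}{N(\im\zeta)^2}.
\]
Fix $\tau_0=J_*/2$ and solve $\partial_\tau\zeta_\tau=M_\tau(\zeta_\tau)$ on $[0,\tau_0]$, starting from $\im\zeta_0\ge L^{-d}$. The solution exists because $\im\zeta_\tau$ increases and $|M(\zeta)|\le\coth\im\zeta$, by (\ref{eq:stielt}). Along it, $M_\tau(\zeta_\tau)$ has derivative $\E'/2$. Let $y_\tau:=\im M_\tau(\zeta_\tau)$. As long as $y_\tau\ge y_0/2$,
\[
\Big|\log\frac{y_\tau}{y_0}\Big|\le C\int_0^{\tau_0}\frac{t^D+L^{-d}}{(\im\zeta_0+ty_0/2)^2}\,dt\le\frac C{y_0^2}+\frac C{y_0},
\]
where we used $D>1$. If $y_0$ exceeds a suitable constant, the right-hand side is smaller than $\log2$, and so $y_\tau\ge y_0/2$ up to $\tau_0$. In that case $y_0/2\le\coth(\tau_0y_0/2)$, which again bounds $y_0$ by a constant. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

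We restore the index $L$, and write $\theta=\theta_c-\delta$. Estimates that are uniform in $L$ pass to the limit by Proposition \ref{prp:lim}.

\subsection{The susceptibility}

\step{Lower bounds.}
For every $J$ satisfying $(H)$, Eq.~(\ref{eq:room}) gives
\begin{equation}\label{eq:low1}
\chi(\theta_c-\delta)\ge c\,\delta^{-1/2}.
\end{equation}
Assume now $(U_\alpha)$ with $d/3<\alpha<1$. Since $\alpha<1$, we have $\sum_xJ(x)\min\{1,|x|/r\}\le Cr^{-\alpha}$ for $r\ge1$. Lemma \ref{lem:corr}(c) then yields
\begin{equation}\label{eq:tail}
\sum_{|x|>r}G_L(x)\le C_1\chi_L^2\,r^{-\alpha}.
\end{equation}
By Lemma \ref{lem:corr}(a) and Young's convolution inequality,
\[
\chi_L'\le2\sum_{y,z}\sqrt{G_L(y)G_L(z)G_L(y-z)}\le2\Big(\sum_xG_L(x)^{3/4}\Big)^2 .
\]
Let $r:=\chi_L^{1/\alpha}\ge1$. We split the last sum into the ball $|x|\le r$ and the shells $2^jr<|x|\le2^{j+1}r$. H\"older's inequality and (\ref{eq:tail}) give
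\[
\sum_xG_L(x)^{3/4}\le C\sum_{j\ge0}(2^jr)^{d/4}\big(2^{-j\alpha}\chi_L\big)^{3/4}\le C\chi_L^{(D+3)/4},
\]
where the series converges because $d<3\alpha$. Thus $\chi_L'\le C\chi_L^{(D+3)/2}$. We integrate this inequality up to $\theta_L$, where $\chi_L$ diverges, and let $L\to\infty$. The result is
\begin{equation}\label{eq:low2}
\chi(\theta_c-\delta)\ge c\,\delta^{-\frac2{D+1}}=c\,\delta^{-\frac{2\alpha}{d+\alpha}} .
\end{equation}

\step{Upper bounds.}
Assume $(L_\alpha)$. By (\ref{eq:low1}), $u:=1/\chi(\theta)\le a_*$ for small $\delta$.

Let $D<3$ and $a\le a_*$. Consider a compact interval in $[0,\theta_c)$ on which $a<1/\chi<2a$. The same inequalities hold there for $\chi_L$ when $L$ is large. By Theorem \ref{thm:flow}(i), the interval has length at most $Ca^{(D+1)/2}$. Since $\chi$ is strictly increasing, summing over $a=2^{-j}u$, $j\ge1$, gives $\delta\le Cu^{(D+1)/2}$.

Let $D>3$. By Theorem \ref{thm:flow}(ii), $(\chi^{-2})'\le-c$ near $\theta_c$, and integration gives $u^2\ge c\delta$.

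In both cases we have obtained
\begin{equation}\label{eq:up}
\chi(\theta_c-\delta)\le C\delta^{\sigma-1}\qquad(\alpha\ne d/3).
\end{equation}

\subsection{The distribution of the zeros}
Let $F(r):=\mu([\theta_c,\theta_c+r])$. Suppose that, for small $\delta$,
\[
c\,\delta^{-\gamma_1}\le\chi(\theta_c-\delta)\le C\delta^{-\gamma_2},\qquad 0<\gamma_1\le\gamma_2<2 .
\]
We claim that, for small $r$,
\begin{equation}\label{eq:taub}
c\,r^{(2-\gamma_1)\gamma_2/\gamma_1}\le F(r)\le Cr^{2-\gamma_2}.
\end{equation}
The upper bound follows from $\chi(\theta_c-r)\ge F(r)/(2r)^2$, and it extends trivially to all $r\le\pi$. For the lower bound, recall that $\mu$ is even, and that $\sin(\phi+\theta)\ge\sin(\phi-\theta)$ for $0\le\theta\le\phi\le\pi/2$. Hence
\[
c\,\delta^{-\gamma_1}\le\chi(\theta)\le C\int_{[\theta_c,\pi/2]}\frac{\mu(d\phi)}{(\phi-\theta)^2}\le C\delta^{-2}F(r)+Cr^{-\gamma_2}.
\]
In the last step we applied the upper bound on $F$ to the dyadic shells of $\phi-\theta_c>r$. Take $\delta=\varepsilon r^{\gamma_2/\gamma_1}$, with $\varepsilon$ small and fixed. The last term is then absorbed by the left-hand side, and $F(r)\ge c\,\delta^{2-\gamma_1}$. This proves (\ref{eq:taub}).

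\subsection{The two-point function}
Let $d/3<\alpha<1$. The bound (\ref{eq:tail}) is uniform in $L$. It therefore holds for $G$ and $\chi$, and it implies that $\sum_xG(x;\theta)=\chi(\theta)$.

For large $r$, choose $\theta$ with $\chi(\theta)=r^\alpha/(2C_1)$. By (\ref{eq:tail}) and monotonicity in $\theta$,
\[
\sum_{|x|\le r}G(x;\theta_c)\ge\sum_{|x|\le r}G(x;\theta)\ge\chi(\theta)/2=c\,r^\alpha .
\]
For the converse, apply Lemma \ref{lem:rem} with $K$ uniform on $\{|x|\le r\}$, and let $L\to\infty$. For $\theta<\theta'<\theta_c$ we get
\[
\sqrt{\E(\theta')}\le\sqrt{\E(\theta)}+M(\theta')-M(\theta),\qquad \E(\theta)\le r^{-d}\chi(\theta).
\]
Choose $\delta=r^{-(d+\alpha)/2}$. By (\ref{eq:up}), $\chi(\theta)\le Cr^\alpha$. Since $\sigma>0$, integrating (\ref{eq:up}) gives $M(\theta')-M(\theta)\le C\delta^\sigma=Cr^{(\alpha-d)/2}$. Letting $\theta'\to\theta_c$ we obtain $\E(\theta_c)\le Cr^{\alpha-d}$. This proves the first relation in (\ref{eq:main2}) for large $r$. It extends to all $r\ge1$, by monotonicity and $G(0;\theta)\ge1$.

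Finally, (\ref{eq:tail}) gives $\xi\le C\chi^{1/\alpha}$, while $\chi/2\le\sum_{|x|\le\xi}G(x;\theta_c)\le C\xi^\alpha$. Hence $\xi\asymp\chi^{1/\alpha}$.

\subsection{Conclusion}
Item (i) follows from (\ref{eq:low2}), (\ref{eq:up}), (\ref{eq:taub}) with $\gamma_1=\gamma_2=1-\sigma$, and the preceding subsection. Items (ii) and (iv) follow from (\ref{eq:low1}), (\ref{eq:up}) and (\ref{eq:taub}).

For item (iii), notice that $(L_\alpha)$ implies $(L_{\alpha'})$ for $\alpha'>\alpha$, and that $(U_\alpha)$ implies $(U_{\alpha'})$ for $\alpha'<\alpha$. If $\alpha=d/3$, we use (\ref{eq:low1}) together with (\ref{eq:up}) for $\alpha'\downarrow\alpha$. If $\alpha=1>d/3$, we use (\ref{eq:up}) together with (\ref{eq:low2}) for $\alpha'\uparrow1$. In both cases $\gamma_1$ and $\gamma_2$ can be taken arbitrarily close to $1-\sigma$ in (\ref{eq:taub}). The case $\alpha=1<d/3$ is contained in (ii).

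For item (v), Theorem \ref{thm:flow}(iii) gives $\im M\le C$ in the upper half-plane. By Stieltjes inversion, $\mu$ has a density bounded by $C/\pi$. Theorem \ref{thm:main} is proved. \qed

\appendix
\section{Proof of the technical lemmas}\label{app:lem}

\subsection{Proof of Lemma \ref{lem:cau}}
The function $Z$ is even and entire of order one, with real zeros $\pm\phi_j$, where $\phi_j\ge\bar\theta$. Hadamard's factorization gives
\[
\chi(\zeta)=\frac1{|\Lambda|}\sum_j\Big[\frac1{(\phi_j-\zeta)^2}+\frac1{(\phi_j+\zeta)^2}\Big],\qquad
\chi'(\zeta)=\frac4{|\Lambda|}\sum_j\frac{\zeta(3\phi_j^2+\zeta^2)}{(\phi_j^2-\zeta^2)^3}.
\]
Each term of the first sum is log-convex on $[0,\bar\theta)$, and hence so is $\chi$. In the disc $|\zeta-\theta|\le\ell/2$ we have
\[
|\phi_j\pm\zeta|\ge(\phi_j\pm\theta)/2,\qquad |\zeta|\le3\theta/2,\qquad |3\phi_j^2+\zeta^2|\le4\phi_j^2 .
\]
Therefore $|\chi(\zeta)|\le4\chi(\theta)$ and $|\chi'(\zeta)|\le128\chi'(\theta)$ in that disc. The claims follow from Cauchy's formula. \qed

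\subsection{A representation by sums of squares}
The identity below is an Ising analogue of the Christoffel--Darboux formula of Heilmann and Lieb \cite{HL}. Duplicated spins were used for complex fields by Dunlop \cite{Du}. The positivity of the left-hand side of (\ref{eq:CD}) is also a general property of stable polynomials \cite{Br}. For $X\subset V$, we denote by $Z_{V\setminus X}$ the partition function with the sites of $X$ deleted.

\begin{lemma}\label{lem:CD}
Let $V$ be a finite set with nonnegative couplings, let $x,y\in V$, and let $Z=Z_V$. There are numbers $a_{xy}(X)\ge0$, independent of the fields, such that
\begin{equation}\label{eq:CD}
\partial_xZ\,\partial_yZ-Z\,\partial_x\partial_yZ=\sum_{X\subset V}a_{xy}(X)\,Z_{V\setminus X}^2 .
\end{equation}
They vanish unless $X$ contains $x$ and $y$ and is connected by positive couplings.

Suppose that the fields are real and that $Z\ne0$. Put $P_{xy}(X):=a_{xy}(X)Z_{V\setminus X}^2/Z^2$. Then $P_{xy}\ge0$ and $W_{xy}=\sum_XP_{xy}(X)$. Moreover, for every $z\in V$,
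\begin{equation}\label{eq:mark}
W_{xyz}^2\le4W_{xy}W_{xz}W_{yz},\qquad \sum_{X\ni z}P_{xy}(X)\le\frac{W_{xz}W_{zy}}{1+W_z^2}.
\end{equation}
\end{lemma}
\begin{proof}
Take two copies $s,s'$ of the spins, and let $p=(s+s')/2$ and $q=(s-s')/2$. At each site, one of $p_v,q_v$ vanishes and the other equals $\pm1$. The left-hand side of (\ref{eq:CD}) is
\[
2\sum_{s,s'}q_xq_y\exp\Big(2\sum_{\{v,w\}}J_{vw}(p_vp_w+q_vq_w)+2i\sum_v\theta_vp_v\Big).
\]
Write $e^{2J_{vw}q_vq_w}=1+f_{vw}$, and expand the product into a sum over graphs on $V$. Let $X$ be the vertex set of the component of $x$. A term vanishes unless $q\ne0$ on $X$. In that case $p=0$ on $X$, so the fields in $X$ and the $p$-couplings touching $X$ drop out. If $y\notin X$, the sum over $q|_X$ vanishes by symmetry. If $y\in X$, the sum over graphs and spins on $V\setminus X$ gives $Z_{V\setminus X}^2$. This proves (\ref{eq:CD}), with
\[
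a_{xy}(X)=2\sum_{q\in\{\pm1\}^X}q_xq_y\sum_{\Gamma\text{ connected on }X}\ \prod_{\{v,w\}\in\Gamma}f_{vw}.
\]
On $X$ we have $f_{vw}=\cosh2J_{vw}-1+q_vq_w\sinh2J_{vw}$. These coefficients are nonnegative, and every monomial in $q$ has a nonnegative sum. Hence $a_{xy}(X)\ge0$. For real fields all partition functions are real, by spin-flip symmetry. So $P_{xy}\ge0$, and dividing (\ref{eq:CD}) by $Z^2$ gives $W_{xy}=\sum_XP_{xy}(X)$.

Now add a real number $\varphi$ to $\theta_z$. Since $\partial_z^2Z=-Z$, this multiplies $Z$ by
\[
b:=\cos\varphi-W_z\sin\varphi .
\]
Differentiating $W-\log b$ twice, we see that the left-hand side of (\ref{eq:CD}) becomes
\begin{equation}\label{eq:quad}
Z^2\big(b^2\,W_{xy}+b\sin\varphi\,W_{xyz}+\sin^2\varphi\,W_{xz}W_{yz}\big),
\end{equation}
where $Z$ and $W$ are evaluated before the shift. This holds for $b\ne0$, and then for all $\varphi$ by continuity. By (\ref{eq:CD}), the expression (\ref{eq:quad}) is nonnegative. The vector $(b,\sin\varphi)$ takes every direction, so the discriminant gives the first inequality in (\ref{eq:mark}).

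The terms of (\ref{eq:CD}) with $z\in X$ do not depend on $\varphi$, and the other terms are nonnegative. The sum of the former is therefore at most (\ref{eq:quad}), for every $\varphi$. We choose $\varphi$ such that $b=0$. Then $\sin^2\varphi=1/(1+W_z^2)$, and the second inequality follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:corr}}
Item (a) is the first inequality in (\ref{eq:mark}). Items (b) and (c) are counterparts, in an imaginary field, of the tree graph inequality \cite{AN} and of Simon's inequality \cite{Si}.

\step{Proof of item (b).}
Fix $X\subset\Lambda$, and multiply all couplings that touch $X$ by $t\in[0,1]$. Their sum at $t=1$ is at most $|X|\,\|J\|$. By (\ref{eq:dJ}) and Lemma \ref{lem:pos}, for every such $t$,
\[
\frac{\partial}{\partial J_{vw}}\sum_zW_z=\sum_z\big(W_vW_{wz}+W_wW_{vz}-W_{vwz}\big)\le2M\chi ,
\]
where $M$ and $\chi$ refer to $t=1$. At $t=0$ the partition function is $(2\cos\theta)^{|X|}Z_{\Lambda\setminus X}$, and it does not vanish. Integrating in $t$ and using $\tan\theta\le M$, we obtain
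\[
\partial_\theta\log\frac{Z_{\Lambda\setminus X}}{Z}\le|X|\,M\,(1+2\|J\|\chi).
\]
We differentiate $\chi=\sum_{y,X}P_{0y}(X)$, write $|X|=\sum_z\mathbf 1_{z\in X}$, and apply (\ref{eq:mark}):
\[
\chi'\le2M(1+2\|J\|\chi)\sum_{y,z}\frac{W_{0z}W_{zy}}{1+M^2}\le(1+2\|J\|\chi)\chi^2 .
\]
The claim follows because $\chi\ge1$.

\step{Proof of item (c).}
Replace each bond $\{v,w\}$ by two bonds through a new spin $e$, which carries no field. Give both new bonds the coupling $j\ge0$ defined by $\tanh^2j=\tanh J_{vw}$. Summing over $s_e$ restores the original model, up to a positive constant. The conditional mean of $s_e$ is $\frac12\tanh(2j)(s_v+s_w)$, and $\frac14\tanh^2(2j)\le\tanh^2j\le J_{vw}$. Therefore, for original sites $x$ and $y$,
\[
W_{xe}W_{ey}\le J_{vw}(W_{xv}+W_{xw})(W_{vy}+W_{wy}).
\]
Apply Lemma \ref{lem:CD} to the enlarged graph, and consider the metric $\rho(x,y):=\min\{1,|x-y|/r\}$ on the torus. If $P_{xy}(X)\ne0$, then $X$ contains a path from $x$ to $y$. So $\rho(x,y)$ is at most the sum of $\rho(v,w)$ over the bonds whose new spin $e$ belongs to $X$. By (\ref{eq:mark}) with $z=e$,
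\[
\rho(x,y)W_{xy}\le\sum_{\{v,w\}}\rho(v,w)J_{vw}(W_{xv}+W_{xw})(W_{vy}+W_{wy}).
\]
Summing over $x,y\in\Lambda$ and dividing by $|\Lambda|$ gives the claim. \qed

\section{The infinite-volume limit}\label{app:lim}

Here we prove Proposition \ref{prp:lim}. We use the Simon--Lieb inequality at zero field \cite{Si,Li}, in the following form (see also \cite{DT}). For a finite set $A\ni0$ and $z\notin A$,
\[
\langle s_0s_z\rangle\le\sum_{x\in A,\ y\notin A}\langle s_0s_x\rangle_A\,J_{xy}\,\langle s_ys_z\rangle ,
\]
where $\langle\cdot\rangle_A$ is the free state on $A$. Take $A=\{|x|\le r\}$. On $\Z^d$, the sum $\sum_{x\in A,\,y\notin A}\langle s_0s_x\rangle_AJ_{xy}$ is bounded by the tail $|y|>r$ of the convolution of $J$ with the infinite-volume two-point function. By $(H)$, we can fix $r$ so that it is at most $1/2$. For $L>4r+1$, the same sum on the torus is no larger. Summing the inequality over $z\in\Lambda\setminus A$ gives $\chi_L(0)\le|A|+\chi_L(0)/2$. Thus $\sup_L\chi_L(0)<\infty$, and $\theta_L\ge c$ by (\ref{eq:room}).

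Weak convergence of $\mu_L$ implies $\limsup\theta_L\le\theta_c$. Suppose that $\theta_L\to\theta_*<\theta_c$ along a subsequence. For $0\le\theta<\theta_*$, Eq.~(\ref{eq:stielt}) gives $\chi_L(\theta)\to\chi(\theta)$ along that subsequence. Then (\ref{eq:room}) gives $\chi(\theta)\ge c(\theta_*-\theta)^{-1/2}$. This is impossible, since $\chi$ is analytic at $\theta_*$. Hence $\theta_L\to\theta_c>0$.

The convergence of $M_L$ and $\chi_L$ now follows from (\ref{eq:stielt}). By Lemma \ref{lem:pos}, $|G_L(x;\theta)|\le\chi_L(|\theta|)$ for $|\theta|<\theta_L$. Montel's theorem and a diagonal argument give the last statement. \qed

\end{document}
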